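# Sidon sets are finite unions of almost independent sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Sidon set of integers, or in any torsion-free abelian group, is a finite union of sets with Sidon constant at most $1+\varepsilon$. Each piece can be coupled with a family of independent uniform variables so that every character is close to its partner. In an arbitrary abelian group, a set with Sidon constant $S$ is a union of $O(S^2)$ sets whose Sidon constants are bounded by an absolute constant. If the set has $n$ elements, all nonzero, it is a union of $O(S^2\log\log n)$ quasi-independent sets. Finally, we answer a question of Kalton by proving that every Sidon set is an analytic Sidon set.

## 1. Introduction

Let $\Gamma$ be a discrete abelian group, written additively, and let $G$ be its compact dual. Write $\mathbb T$ for the unit circle. Integrals over compact groups use Haar probability measure. The letters $c,C$ denote positive absolute constants that may change from line to line.

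A set $E\subset\Gamma$ is *Sidon* if there is a constant $S$ such that
$$\sum_{\gamma\in E}|a_\gamma|\le S\,\Big\|\sum_{\gamma\in E}a_\gamma\gamma\Big\|_\infty$$
for all finitely supported complex $(a_\gamma)$. The least such $S$ is the *Sidon constant* $S(E)$.

A set is *quasi-independent* if it satisfies no nontrivial relation with coefficients in $\{-1,0,1\}$. A set $F$ is *$\varepsilon$-Kronecker* if for every $\psi:F\to\mathbb T$ there is $x\in G$ with $|\gamma(x)-\psi(\gamma)|<\varepsilon$ for all $\gamma\in F$. For $\varepsilon\le1/2$ such sets are sets of interpolation ($I_0$ sets), with absolute constants [12, Theorem 2].

### Previous results

Finite unions of Sidon sets are Sidon, by Drury's theorem [5]. The basic structural problem goes the other way: is every Sidon set a finite union of sets that are, in some sense, independent? In general groups the main known results are *proportional*. They say that every finite subset of a Sidon set not containing $0$ has a subset of proportional size that is

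- quasi-independent (Pisier [20]; see also Bourgain [3]);
- $I_0$ with uniform constants (Ramsey [21]);
- $\varepsilon$-Kronecker for some $\varepsilon<\sqrt2$, if $\Gamma$ is torsion-free (Graham and Hare [8]);
- Sidon with constant at most $1+\varepsilon$, if $\Gamma$ is torsion-free (Hare and Yang [9]).

Iterating any of these partitions an $n$-element Sidon set into $O(\log n)$ pieces. This gives no finite partition of an infinite set.

Finite partitions into quasi-independent sets are known when $\Gamma$ has bounded exponent. This is due to Malliavin-Brameret and Malliavin [16] for prime exponent, to Varopoulos and Bourgain for squarefree exponent (see [2, 15]), and to Lewko [15] in general. The proofs use linear algebra over finite fields. In arbitrary groups, Bourgain [2] showed that a finite partition removes all $\{-1,0,1\}$-relations up to any fixed length.

### New results

Our main theorem turns the proportional theorem of Hare and Yang into a partition theorem.

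**Theorem 1.** *Let $\Gamma$ be torsion-free, let $E\subset\Gamma\setminus\{0\}$ have Sidon constant $S$, and let $0<\varepsilon\le1/2$. Then $E$ can be partitioned into at most*
$$C S^2\varepsilon^{-1/2}\log(1/\varepsilon)$$
*sets $F$, each with the following properties.*

1. *There is a probability measure on $G\times\mathbb T^F$, with Haar marginals, under which $\mathbb E|\gamma(x)-u_\gamma|^2\le\varepsilon$ for every $\gamma\in F$.*
2. *For every $\psi:F\to\mathbb T$ there is a probability measure $\mu$ on $G$ with $\int|\gamma-\psi(\gamma)|^2\,d\mu\le\varepsilon$ for every $\gamma\in F$.*
3. *$S(F)\le1+\varepsilon$.*

The exponents of $S$ and of $\varepsilon$ are each best possible, already in $\mathbb Z$ (Section 4). Some restriction on torsion is needed, as the Rademacher functions show. Without any restriction we have the following.

**Theorem 2.** *There is an absolute constant $S_0$ such that, in every abelian group, every set with Sidon constant $S$ is a union of at most $CS^2$ sets with Sidon constant at most $S_0$.*

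It is a classical question whether every Sidon set not containing $0$ is a finite union of quasi-independent sets, or of $I_0$ sets. We do not settle these two questions. In torsion-free groups, Theorem 1 reduces both to sets with Sidon constant arbitrarily close to $1$. We also improve the bound $O(\log n)$ exponentially.

**Theorem 3.** *Let $E\subset\Gamma\setminus\{0\}$ have $n$ elements and Sidon constant $S$.*

*(a) For $0<\alpha\le1/16$, all but at most $\alpha n$ elements of $E$ can be covered by $CS^2\log\log(1/\alpha)$ quasi-independent sets. In particular, $E$ is a union of at most $CS^2\log\log(n+16)$ quasi-independent sets.*

*(b) If $\Gamma$ is torsion-free and $0<\varepsilon\le1$, then $E$ is a union of at most $C_\varepsilon S^2\log\log(n+16)$ sets that are $\varepsilon$-Kronecker.*

Our last result concerns vector-valued series. Pisier [19] proved that, for a Sidon set $\{\gamma_k\}$ and a Banach space $X$,
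$$\Big\|\sum x_k\gamma_k\Big\|_{L_p(X)}\asymp\Big\|\sum x_k\epsilon_k\Big\|_{L_p(X)},\tag{1}$$
where the $\epsilon_k$ are independent random signs. Kalton [12] showed that (1) holds for all quasi-Banach spaces exactly when the set is $I_0$.

A quasi-Banach space is *A-convex* if it has an equivalent plurisubharmonic quasi-norm. Kalton called a set *analytic Sidon* if (1) holds for every A-convex $X$. He proved that finite unions of Hadamard sequences are analytic Sidon, and left open whether all Sidon sets are. For general Sidon sets, (1) was known for natural spaces [12] and for spaces of nontrivial cotype (Kalton and Tam [13]).

As in [12], quasi-norms are taken to be continuous. By the Aoki–Rolewicz theorem, each satisfies
$$\Big\|\sum x_i\Big\|\le D\Big(\sum\|x_i\|^r\Big)^{1/r}\tag{2}$$
for some $0<r\le1$ and $D\ge1$.

**Theorem 4.** *Every Sidon set is an analytic Sidon set. More precisely, let $X$ have a plurisubharmonic quasi-norm satisfying (2). Let $0<p\le\infty$ and $s=\min(p,r)$. If $E$ has Sidon constant $S$, then*
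$$\Big\|\sum_{\gamma\in E} f(\gamma)x_\gamma\gamma\Big\|_{L_p(X)}\le C(s,D)\,S^{2/s-1}\,\|f\|_\infty\Big\|\sum_{\gamma\in E} x_\gamma\gamma\Big\|_{L_p(X)}$$
*for all $f\in\ell_\infty(E)$ and all finitely supported $(x_\gamma)$ in $X$. The exponent $2/s-1$ is best possible.*

### Method

For Theorems 1–3 we replace the linear span of a set $A$ by the large spectrum of a product of heat kernels indexed by $A$. This "span" contains only $O(|A|)$ elements of a Sidon set. A correlation inequality shows that it is monotone in $A$. The same inequality shows that a character outside it has small conditional mean, whatever noisy values of the characters in $A$ are observed.

This span need not satisfy the exchange axiom, so matroid theory does not apply. Monotonicity and linear size turn out to suffice for a partition theorem. The proof of Theorem 4 is independent of the others and rests on Nehari's theorem.

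## 2. A partition lemma

The following proof adapts Haxell's alternating-tree method [10]. Results of this kind can also be obtained from the topological Hall theorem [1] and the connectivity of conic complexes (see [6]).

**Lemma 5.** *Let $E$ be a finite set and $\rho>0$. Suppose $\operatorname{cl}:2^E\to2^E$ satisfies*
$$A\subset B\ \Rightarrow\ \operatorname{cl}(A)\subset\operatorname{cl}(B),\qquad |\operatorname{cl}(A)|\le\rho|A|.$$
*Let $k\ge2\rho$ be an integer. Then $E$ can be partitioned into at most $k$ linearly ordered sets so that no element belongs to $\operatorname{cl}$ of the set of its predecessors in its own part.*

*Proof.* A *word* is a finite sequence of entries, each with a *label* in $E$ and a *colour* in $\{1,\dots,k\}$. The closure of a set of entries means $\operatorname{cl}$ of the set of their labels. An entry is *valid* if its label is outside the closure of the earlier entries of its colour. Deleting other entries preserves validity.

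Call $A\subset E$ *coverable* if there is a word of valid entries whose labels list $A$ without repetition. We must show that $E$ is coverable. If it is not, there are a coverable $A$ and $u\notin A$ such that $A\cup\{u\}$ is not coverable.

A *configuration of length $m\ge1$* is a word with $m$ entries $p_1,\dots,p_m$, occurring in this order, marked as *pending*. The other entries are *regular*, and distinct regular entries $b_1,\dots,b_{m-1}$ are specified. We require:

- **(a)** The regular entries are valid in the whole word, and their labels list $A$ without repetition.
- **(b)** Each $b_i$ precedes $p_i$.
- **(c)** The label of $p_i$ is $u$ or the label of some $b_h$ with $h<i$.
- **(d)** The label of $p_i$ is outside the closure of those entries among $p_1,b_1,\dots,p_{i-1},b_{i-1}$ that have the colour of $p_i$.

Since $\operatorname{cl}(\emptyset)=\emptyset$, appending a pending entry labelled $u$ to a word covering $A$ gives a configuration. There are only finitely many configurations, because $m\le|A|+1$. Choose one whose signature
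$$(\text{position of }p_1,\ \dots,\ \text{position of }p_m,\ \infty,\ \infty,\dots)$$
is lexicographically least.

*Suppose $p_m$ is valid.* If its label is $u$, deleting the other pending entries shows that $A\cup\{u\}$ is coverable. So it has the label of some $b_h$ with $h<m$. Delete $b_h$ and $p_{h+1},\dots,p_{m-1}$, and declare $p_m$ regular. With $p_1,\dots,p_h$ and $b_1,\dots,b_{h-1}$, this is a configuration of length $h$. No position has increased, and by (b) the position of $p_h$ has decreased. This contradicts minimality.

*Suppose $p_m$ is not valid.* By (d) and monotonicity, some earlier entry of its colour is not among $p_1,b_1,\dots,p_{m-1},b_{m-1}$. This entry is regular; call it $b_m$. Some colour occurs at most $2m/k$ times among $p_1,b_1,\dots,p_m,b_m$, and the closure of those entries has at most $2\rho m/k\le m$ elements. The element $u$ and the labels of $b_1,\dots,b_m$ are $m+1$ distinct elements, so one of them is outside this closure. Append a pending entry $p_{m+1}$ with that label and that colour. The result is a configuration with smaller signature, again a contradiction. ∎

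## 3. A Gaussian substitute for the span

For $t>0$ let
$$W_t(w)=\sum_{m\in\mathbb Z}e^{-tm^2}w^m\qquad(w\in\mathbb T).$$
This is the density of $e^{ig}$, where $g$ is a centred Gaussian of variance $2t$. Thus $W_t(\bar w)=W_t(w)$ and $0<W_t\le1+\sqrt{\pi/t}$.

For a finite set $A\subset\Gamma$, $z\in\mathbb T^A$ and $\chi\in\Gamma$, put
$$R_{A,t,z}(x)=\prod_{\gamma\in A}W_t(\gamma(x)\bar z_\gamma),\qquad \Lambda_\chi=\Big\{\lambda\in\mathbb Z^A:\sum_{\gamma\in A}\lambda_\gamma\gamma=\chi\Big\}.$$
The Fourier coefficients of the positive function $R_{A,t,z}$ are
$$Z_{A,t}(\chi;z)=\int_G R_{A,t,z}\,\bar\chi=\sum_{\lambda\in\Lambda_\chi}e^{-t|\lambda|^2}z^{-\lambda},$$
where $|\lambda|$ is the Euclidean norm. Define
$$\phi_{A,t}(\chi)=\frac{Z_{A,t}(\chi;\mathbf 1)}{Z_{A,t}(0;\mathbf 1)}.$$
In particular, $\phi_{\emptyset,t}$ is the indicator of $\{0\}$.

Part (i) of the next lemma is the heat-kernel form of an inequality of Messager, Miracle-Solé and Pfister [17]. Its proof is Ginibre's duplication of variables [7]. Regev and Stephens-Davidowitz [22] use the same device for Gaussians on lattices and prove monotonicity statements related to (ii).

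**Lemma 6.** *For all $A,t,\chi,z$ as above:*

*(i) $|Z_{A,t}(\chi;z)|\le\phi_{A,t}(\chi)\,Z_{A,t}(0;z)$.*

*(ii) $\phi_{A,t}\le\phi_{B,t}$ for every finite $B\supset A$.*

*(iii) $\phi_{A,2t}\le\phi_{A,t}^2$.*

*Proof.* (i) Write $z_\gamma=e^{iy_\gamma}$ and drop the subscripts on $Z$. Choose $\theta\in\mathbb R$ such that
$$|Z(\chi;z)|=\sum_{\lambda\in\Lambda_\chi}e^{-t|\lambda|^2}\cos(\lambda\cdot y-\theta).$$
Then $Z(\chi;\mathbf 1)Z(0;z)-|Z(\chi;z)|Z(0;\mathbf 1)$ equals
$$\sum_{\lambda\in\Lambda_\chi,\ \lambda'\in\Lambda_0}e^{-t(|\lambda|^2+|\lambda'|^2)}\big[\cos(\lambda'\cdot y)-\cos(\lambda\cdot y-\theta)\big].$$
Substitute $u=\lambda+\lambda'$ and $v=\lambda-\lambda'$. This is a bijection onto the pairs $u,v\in\Lambda_\chi$ with $u-v\in2\Lambda_0$. We have $|\lambda|^2+|\lambda'|^2=(|u|^2+|v|^2)/2$, and the bracket equals $2\sin\frac{u\cdot y-\theta}2\sin\frac{v\cdot y-\theta}2$. The sum is therefore
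$$2\sum_{Q}\Big(\sum_{u\in Q}e^{-t|u|^2/2}\sin\frac{u\cdot y-\theta}{2}\Big)^2\ge0,$$
where $Q$ runs over the cosets of $2\Lambda_0$ contained in $\Lambda_\chi$.

(ii) Apply (i) to $B$ with $z_\gamma=1$ for $\gamma\in A$, and integrate over the other coordinates of $z$. This gives $Z_{A,t}(\chi;\mathbf 1)\le\phi_{B,t}(\chi)Z_{A,t}(0;\mathbf 1)$.

(iii) By Parseval's identity on $\mathbb T^A$ and (i),
$$Z_{A,2t}(\chi;\mathbf 1)=\int|Z_{A,t}(\chi;z)|^2dz\le\phi_{A,t}(\chi)^2\int Z_{A,t}(0;z)^2dz=\phi_{A,t}(\chi)^2Z_{A,2t}(0;\mathbf 1).\qquad∎$$

From now on $0<t\le1/2$ and $0<\eta\le1/4$. Put
$$L(t,\eta)=\log\big(t^{-1}\log(1/\eta)\big)\ge1.$$
The next lemma combines (iii) with the argument of Chang's large spectrum lemma [4]. It uses Rudin's inequality [23]: if $f$ is a trigonometric polynomial with spectrum in a set of Sidon constant $S$, then $\|f\|_p\le CS\sqrt p\,\|f\|_2$ for $p\ge2$.

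**Lemma 7.** *Let $E\subset\Gamma\setminus\{0\}$ have Sidon constant at most $S$. For every finite $A\subset\Gamma$,*
$$\#\{\gamma\in E:\phi_{A,t}(\gamma)>\eta\}\le CS^2L(t,\eta)\,|A|.$$

*Proof.* We may assume $A\ne\emptyset$. Let $q$ be a power of $2$ with $\log_2(1/\eta)\le q<2\log_2(1/\eta)$, and put $\tau=t/q$. By Lemma 6(iii), $\phi_{A,t}\le\phi_{A,\tau}^q$. Hence $\phi_{A,t}(\gamma)>\eta$ implies $\phi_{A,\tau}(\gamma)>1/2$.

The function $h=R_{A,\tau,\mathbf 1}/Z_{A,\tau}(0;\mathbf 1)$ is a probability density with $\hat h=\phi_{A,\tau}$. Since $Z_{A,\tau}(0;\mathbf 1)\ge1$,
$$\|h\|_\infty\le(1+\sqrt{\pi/\tau})^{|A|}\le e^p,\qquad\text{where } p=CL(t,\eta)|A|\ge2.$$
So $\|h\|_{p'}\le\|h\|_\infty^{1/p}\le e$, where $p'$ is the conjugate exponent. Let $B\subset E$ be a finite set on which $\hat h>1/2$, and let $f=\sum_{\gamma\in B}\gamma$, the sum of the characters as functions on $G$. Then
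$$|B|/2\le\int h\bar f\le e\|f\|_p\le CS\sqrt{p|B|}.$$
Thus $|B|\le CS^2p$. ∎

Call a sequence of distinct elements $\gamma_1,\dots,\gamma_n$ *$(t,\eta,K)$-free* if
$$\phi_{\{\gamma_1,\dots,\gamma_{j-1}\},t}(m\gamma_j)\le\eta\qquad(1\le j\le n,\ 1\le m\le K).$$
By Lemma 6(ii), subsequences of a free sequence are free.

**Proposition 8.** *Let $E\subset\Gamma\setminus\{0\}$ be finite, with Sidon constant at most $S$. Suppose that $K=1$ or that $\Gamma$ is torsion-free. Then $E$ can be partitioned into at most $CKS^2L(t,\eta)$ sequences that are $(t,\eta,K)$-free.*

*Proof.* For $A\subset E$ let
$$\operatorname{cl}(A)=\{\gamma\in E:\phi_{A,t}(m\gamma)>\eta\text{ for some }1\le m\le K\}.$$
This is monotone by Lemma 6(ii). If $\Gamma$ is torsion-free, multiplication by $m$ is injective on $\Gamma$ and surjective on $G$. So $\{m\gamma:\gamma\in E\}$ omits $0$ and has the same Sidon constant as $E$. In either case Lemma 7 gives $|\operatorname{cl}(A)|\le CKS^2L(t,\eta)|A|$. Apply Lemma 5. ∎

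## 4. Torsion-free groups

We use the Erdős–Turán inequality (see [14]). For a probability measure $\nu$ on $\mathbb T$, an arc $I$ of normalized length $|I|$, and $K\ge1$, it states that
$$\big|\nu(I)-|I|\big|\le C\Big(\frac1K+\sum_{m=1}^K\frac{|\hat\nu(m)|}m\Big).$$

**Lemma 9.** *Let $K\ge2$ and let $\gamma_1,\dots,\gamma_n$ be $(t,K^{-2},K)$-free. Let $x$ be Haar distributed on $G$, and let $g_1,\dots,g_n$ be centred Gaussians of variance $2t$, with all these variables independent. Then on the same probability space there is a uniformly distributed $U\in\mathbb T^n$ with*
$$|\gamma_j(x)-U_j|\le|g_j|+C/K\qquad(1\le j\le n).\tag{3}$$

*Proof.* Put $Y_j=\gamma_j(x)e^{ig_j}$. Fix $j$ and let $A=\{\gamma_1,\dots,\gamma_{j-1}\}$. Given $(Y_1,\dots,Y_{j-1})=z$, the variable $x$ has density $R_{A,t,z}/Z_{A,t}(0;z)$. The conditional law $\nu_z$ of $Y_j$ therefore has a positive continuous density. By Lemma 6(i), for every $z$,
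$$|\hat\nu_z(m)|=e^{-tm^2}\frac{|Z_{A,t}(m\gamma_j;z)|}{Z_{A,t}(0;z)}\le K^{-2}\qquad(1\le m\le K).$$

Write $Y_j=e^{2\pi i\sigma_j}$ with $\sigma_j\in[0,1)$, and let $H_j$ be the conditional distribution function of $\sigma_j$ given $Y_1,\dots,Y_{j-1}$. The Erdős–Turán inequality gives $|H_j(\sigma)-\sigma|\le C/K$ on $[0,1]$. Set
$$U_j=e^{2\pi iH_j(\sigma_j)}.$$
Then $|U_j-Y_j|\le C/K$, which gives (3). Moreover $U_j$ is uniform conditionally on $Y_1,\dots,Y_{j-1}$, and these variables determine $U_1,\dots,U_{j-1}$. So the $U_j$ are independent and uniform. ∎

**Proof of Theorem 1.** First let $E$ be finite. Take $K=\lceil C\varepsilon^{-1/2}\rceil$ with $C$ large, and $t=\eta=K^{-2}$. Proposition 8 partitions $E$ into at most $CS^2\varepsilon^{-1/2}\log(1/\varepsilon)$ free sequences. For each such sequence $F$, Lemma 9 gives
$$\|\gamma_j(x)-U_j\|_{L_2}\le\sqrt{2t}+C/K\le\sqrt\varepsilon/2.$$
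This proves property 1.

Given $\psi\in\mathbb T^F$, the vector $U'=\psi\bar U$ is also uniform. Choose $x'$, conditionally on $U'$, so that $(x',U')$ has the same law as $(x,U)$. Then
$$|\gamma_j(x+x')-\psi(\gamma_j)|\le|\gamma_j(x)-U_j|+|\gamma_j(x')-U_j'|.$$
So the law $\mu$ of $x+x'$ has property 2.

For property 3, given $(a_\gamma)$, choose $\psi$ with $a_\gamma\psi(\gamma)=|a_\gamma|$. For the corresponding $\mu$,
$$\operatorname{Re}\int\sum a_\gamma\gamma\,d\mu=\sum|a_\gamma|\Big(1-\tfrac12\int|\gamma-\psi(\gamma)|^2d\mu\Big)\ge(1-\varepsilon/2)\sum|a_\gamma|.$$
Hence $S(F)\le(1-\varepsilon/2)^{-1}\le1+\varepsilon$.

Now let $E$ be infinite, and let $N$ be the bound just obtained for its finite subsets. Properties 1–3 pass to subsets. By compactness of $\{1,\dots,N\}^E$, there is a partition of $E$ into $N$ parts all of whose finite subsets have these properties. Weak-* compactness of probability measures gives the properties for the parts themselves. ∎

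**Proof of Theorem 3(b).** Choose $K=K(\varepsilon)\ge2$ so that the term $C/K$ in (3) is less than $\varepsilon/4$. Put $\eta=K^{-2}$ and $t=\varepsilon^2/(64\log 8n)$. Proposition 8 gives at most $C_\varepsilon S^2\log\log(n+16)$ free sequences. Let $F$ be one of them. In Lemma 9,
$$\mathbb P(|g_j|>\varepsilon/4)\le2e^{-\varepsilon^2/(64t)}=\frac1{4n}.$$
Hence the open set
$$V=\{u\in\mathbb T^F:\ \max_{\gamma\in F}|\gamma(x)-u_\gamma|<\varepsilon/2\text{ for some }x\in G\}$$
has measure at least $3/4$. For every $\psi\in\mathbb T^F$, the sets $V$ and $\psi\bar V$ therefore meet. Thus $\psi$ is a product of two elements of $V$, and $F$ is $\varepsilon$-Kronecker. ∎

**Sharpness in $S$.** The set $\{1,\dots,N\}$ has Sidon constant at most $\sqrt N$. By Rudin's inequality, its subsets of bounded Sidon constant have $O(\log N)$ elements. So the exponent $2$ in Theorems 1 and 2 cannot be lowered.

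**Sharpness in $\varepsilon$.** Let $\varepsilon$ be small and $K=\lfloor(8\varepsilon)^{-1/2}\rfloor$. Let $P$ be the product of the odd primes $p\le K$, and let $E=\{P/p\}_p\subset\mathbb Z$. As $w$ runs over the $P$-th roots of unity, $(w^{P/p})_p$ runs over all tuples whose $p$-th entry is a $p$-th root of unity. Hence $S(E)\le1/\cos(\pi/3)=2$.

Suppose $F\subset E$ has $m$ elements and $S(F)\le1+\varepsilon$, and index $F$ by the corresponding primes. For every $\psi\in\mathbb T^F$ there are $\omega,w\in\mathbb T$ with $\sum_p|\omega w^{P/p}-\psi_p|^2\le2\varepsilon m$. Taking $p$-th powers gives
$$\frac1m\sum_p|\omega^pw^P-\psi_p^p|^2\le2\varepsilon K^2\le\frac14.$$
So the set $\{(\omega^p\zeta)_p:\omega,\zeta\in\mathbb T\}$ is $\frac12$-dense in $\mathbb T^F$ for the normalized Euclidean metric. It has a $\frac12$-net of at most $CK$ points, so $CK$ balls of radius $1$ cover $\mathbb T^F$. Each ball has measure at most $e^{-m/8}$ by Hoeffding's inequality. Thus $m\le C\log K$. Since $|E|\ge cK/\log K$, at least $c\,\varepsilon^{-1/2}/\log^2(1/\varepsilon)$ pieces are needed.

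## 5. Arbitrary groups

The last step of the next proof, random selection followed by removal of a longest relation, follows Pisier [20].

**Lemma 10.** *If $\gamma_1,\dots,\gamma_n$ is $(\frac12,\eta,1)$-free, then eight quasi-independent sets cover all but at most $8\eta n$ of its elements.*

*Proof.* Let $P_j=\prod_{i\le j}(1+\frac12\operatorname{Re}\gamma_i)$. For $w\in\mathbb T$,
$$1+\tfrac12\operatorname{Re}w=\int_{\mathbb T}W_{1/2}(w\bar z)\big(1+\tfrac12e^{1/2}\operatorname{Re}z\big)\,dz,$$
and $\frac12e^{1/2}<1$. So $P_{j-1}$ is a positive mixture of the functions $R_{A,1/2,z}$ with $A=\{\gamma_1,\dots,\gamma_{j-1}\}$. Lemma 6(i) gives $|\int P_{j-1}\bar\gamma_j|\le\eta\int P_{j-1}$, and hence $\int P_j\le(1+\eta/2)\int P_{j-1}$.

Let $\mathcal R$ be the set of $\lambda\in\{-1,0,1\}^n$ with $\sum\lambda_j\gamma_j=0$ in $\Gamma$, including $\lambda=0$. Expanding $P_n$ gives
$$\sum_{\lambda\in\mathcal R}4^{-|\operatorname{supp}\lambda|}=\int P_n\le e^{\eta n/2}.$$
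Colour the indices independently and uniformly with eight colours. Let $\ell_i$ be the largest support size of a $\lambda\in\mathcal R$ supported in colour $i$. Then
$$\mathbb E\,2^{\ell_i}\le\sum_{\lambda\in\mathcal R}2^{|\operatorname{supp}\lambda|}8^{-|\operatorname{supp}\lambda|}\le e^{\eta n/2}.$$
By Jensen's inequality $\mathbb E\ell_i\le\eta n$, so some colouring has $\sum_i\ell_i\le8\eta n$. From each colour class remove the support of a longest relation in it. What remains is quasi-independent, since a further relation could be added to the removed one to give a longer one. ∎

**Proof of Theorem 3(a).** Apply Proposition 8 with $K=1$, $t=1/2$ and $\eta=\alpha/8$, and then apply Lemma 10 to each piece. This uses at most $CS^2\log\log(1/\alpha)$ quasi-independent sets and omits at most $\alpha n$ elements. For $\alpha=1/(n+16)$ nothing is omitted. ∎

**Proof of Theorem 2.** We use Pisier's theorem in its quantitative form [20, 3]: if every finite $B\subset F$ contains a quasi-independent set of size at least $\delta|B|$, then $S(F)$ is bounded in terms of $\delta$ alone.

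Put $0$ in a piece of its own if necessary. By compactness we may assume $E$ is finite. Proposition 8 partitions $E\setminus\{0\}$ into at most $CS^2$ sequences that are $(\frac12,\frac1{16},1)$-free. Every subsequence $B$ of such a sequence is free. By Lemma 10, it contains a quasi-independent set of size at least $|B|/16$. Pisier's theorem with $\delta=1/16$ finishes the proof. ∎

## 6. Every Sidon set is analytic Sidon

We use Nehari's theorem [18] in the following form. Let $H_0^\infty$ be the space of bounded analytic functions on the unit disc that vanish at $0$. For $\sigma\in L_\infty(\mathbb T)$,
$$\min_{h\in H_0^\infty}\|\sigma+h\|_\infty=\big\|(\hat\sigma(-i-j))_{i,j\ge0}\big\|_{\ell_2\to\ell_2}.$$

**Lemma 11.** *Let $b\in\mathbb C$, and let $u\in L_\infty(\mathbb T)$ have mean zero and $\|u\|_\infty\le2$. Then some $h\in H_0^\infty$ satisfies*
$$\|b+u+h\|_\infty^2\le|b|^2+12.$$

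*Proof.* Split the Hankel matrix of $b+u$ into four blocks according to $\ell_2=\mathbb Ce_0\oplus e_0^\perp$. The corner entry is $b$. The other three blocks are blocks of the Hankel matrix of $u$, so each has norm at most $2$. The squared norm of a block matrix is at most the sum of the squared norms of its blocks. ∎

Applied $k$ times, the lemma keeps a sum of $k$ bounded mean-zero increments within $O(\sqrt k)$, after analytic corrections. It can be applied in every coordinate at once, so the number of coordinates plays no role.

**Proof of Theorem 4.** We may assume $E$ is finite. For $f\in\mathbb C^E$, let $N(f)$ be the operator quasi-norm of the multiplier
$$T_f:\sum x_\gamma\gamma\mapsto\sum f(\gamma)x_\gamma\gamma$$
on the $X$-valued polynomials with spectrum in $E$, equipped with the $L_p$ quasi-norm. We need three facts.

First, (2) and $s\le\min(p,r)$ give
$$N\Big(\sum f_i\Big)^s\le D^s\sum N(f_i)^s.\tag{4}$$

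Second, let $V=\{(\omega\gamma(x))_{\gamma\in E}:\omega\in\mathbb T,\ x\in G\}$. Translation invariance gives $N\le1$ on $V$. By the Sidon inequality and the bipolar theorem, the convex hull of the compact set $V$ contains every $f$ with $\|f\|_\infty\le1/S$. In particular $V$ spans $\mathbb C^E$, so
$$\beta=\sup_{\|f\|_\infty\le1}N(f)$$
is finite by (4).

Third, let $\Phi$ be a bounded analytic map from the disc to $\mathbb C^E$, and let $\Omega\subset\mathbb T$ be a set of full measure on which it has radial limits. Then
$$N(\Phi(0))\le\sup_{w\in\Omega}N(\Phi(w)).\tag{5}$$
Indeed, the logarithm of a plurisubharmonic quasi-norm is plurisubharmonic, and hence so is every positive power of the quasi-norm (see [11]). For a fixed polynomial $\varphi$, the function $f\mapsto\|T_f\varphi\|_p^p$ is therefore continuous and plurisubharmonic. For $p=\infty$ the same holds for $f\mapsto\|T_f\varphi\|_\infty$. The sub-mean value inequality and bounded convergence give $\|T_{\Phi(0)}\varphi\|_p\le\sup_{w\in\Omega}\|T_{\Phi(w)}\varphi\|_p$, which implies (5).

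Fix $f$ with $\|f\|_\infty\le1/S$. Choose a step function $v:\mathbb T\to V$ with mean $f$, and put $u=v-f$. Fix an integer $k\ge1$. For $0\le i\le k$, let $M_i$ be the supremum of $N(a)$ over all vectors
$$a=\frac1k\big(v_1+\dots+v_i+(k-i)f-b\big),\qquad v_1,\dots,v_i\in V,\quad\|b\|_\infty^2\le12i.\tag{6}$$
Thus $M_0=N(f)$.

We claim that $M_i\le M_{i+1}$ for $i<k$. Take $a$ as in (6). Lemma 11, applied in each coordinate, gives a bounded analytic $\mathbb C^E$-valued function $h$ with $h(0)=0$ and
$$\|b+u(w)+h(w)\|_\infty^2\le12(i+1)\quad\text{for almost every }w\in\mathbb T.$$
Let $\Phi=a-h/k$. Then $\Phi(0)=a$, and almost everywhere on $\mathbb T$,
$$\Phi(w)=\frac1k\Big(v_1+\dots+v_i+v(w)+(k-i-1)f-\big(b+u(w)+h(w)\big)\Big).$$
This has the form (6) with $i+1$ in place of $i$. The claim follows from (5).

Consequently, by (4),
$$N(f)^s\le M_k^s\le D^s\big(k^{1-s}+\beta^s(12/k)^{s/2}\big).$$
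Taking the supremum over $f$ gives
$$\beta^s\le(DS)^sk^{1-s}+(DS)^s(12/k)^{s/2}\beta^s.$$
Choose $k=\lceil12\cdot4^{1/s}D^2S^2\rceil$. The last term is then at most $\beta^s/2$, so
$$\beta\le2^{1/s}DS\,k^{1/s-1}\le C(s,D)\,S^{2/s-1}.$$
This is the stated inequality. It implies (1) by averaging over unimodular multipliers [12, Lemma 1]. So every Sidon set is analytic Sidon.

For sharpness take $X=\mathbb C$, $p=s\le1$, and $E=\Gamma=\mathbb Z/q\mathbb Z$ with $q$ an odd prime. Then $S\le\sqrt q$. The multiplier $f(j)=e^{2\pi ij^2/q}$ maps the indicator of a point to a function of constant modulus $q^{-1/2}$. Its quasi-norm on $L_s$ is therefore at least $q^{1/s-1/2}\ge S^{2/s-1}$. ∎
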